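\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{Shallow minors, the Hall ratio and the inverse Ackermann function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The \emph{Hall ratio} of a graph is the largest value of $|V(H)|/\alpha(H)$ among its subgraphs $H$.
Dvo\v{r}\'ak, Ossona de Mendez and Wu asked whether a graph class must have bounded expansion
if its shallow minors at each fixed depth have bounded Hall ratio. We show that the answer is no,
and we determine how dense such a class can be. This follows from two results.
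\begin{itemize}
\item For all $r$ and $\eps>0$, there are graphs of arbitrarily large average degree in which every minor
at depth $r$ becomes a forest after deleting an $\eps$-fraction of its vertices.
\item For fixed $k\ge 4$ and $\ell\ge 1$, the maximum number of edges of an $n$-vertex graph containing no subdivision
of a $k$-regular graph with paths of length at most $\ell$ is $\Theta\bigl(n\lambda_{\lfloor\log_2\ell\rfloor}(n)\bigr)$.
Here $\lambda_0,\lambda_1,\lambda_2,\ldots$ is the inverse Ackermann hierarchy
$\log\log,\log^*,\log^{**},\ldots$, and the case $\ell=1$ is the Erd\H{o}s--Sauer problem.
\end{itemize}
The same hierarchy gives the densities that force shallow minors of large Hall ratio.
At large constant average degree, the depth needed to find such a minor has order $2^{\lambda(n)}$,
where $\lambda$ is the inverse Ackermann function.
\end{abstract}

\section{Introduction}

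The simplest reason for a graph to need many colors is that it has a subgraph without large independent sets.
This obstruction is measured by the \emph{Hall ratio} $\rho(G)$, the maximum of $|V(H)|/\alpha(H)$
over the non-null subgraphs $H$ of $G$, where $\alpha$ is the independence number.
Its place among the clique number, the fractional chromatic number and the chromatic number is given by
$$\omega(G)\le\rho(G)\le\chi_f(G)\le\chi(G).$$
Harris~\cite{harris} conjectured that $\chi_f=O(\rho)$. This was disproved by Blumenthal et al.~\cite{blum}
and by Dvo\v{r}\'ak, Ossona de Mendez and Wu~\cite{dow}, who found graphs with Hall ratio at most $18$ and arbitrarily large
fractional chromatic number. Steiner~\cite{steiner} lowered the constant and solved two of the three problems posed in~\cite{dow},
the first of them up to lower order factors. Davies, Hatzel and Yepremyan have announced
that $18$ can be replaced by $2+\eps$; see~\cite{bint}.

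The third problem of~\cite{dow} concerns shallow minors. A \emph{minor of $G$ at depth $r$} is a graph
obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $r$.
A class has \emph{bounded expansion} if, for each $r$, the minors at depth $r$ of its members have bounded average degree.
This notion is central to the theory of sparse graphs~\cite{sparsity}, in part because it is so robust.
One obtains the same classes on replacing the average degree by the chromatic number~\cite{subdivchar,sparsity}
or by the fractional chromatic number~\cite{dow}. The clique number gives the larger family of \emph{nowhere dense} classes.
Dvo\v{r}\'ak et al.~\cite[Problem~8]{dow} asked whether the Hall ratio also characterizes bounded expansion.
Their construction does not decide this, as it only controls $1$-subdivisions.

We give a negative answer in a strong form. Call a graph $H$ \emph{$\eps$-acyclic} if it can be turned into a forest by deleting
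at most $\eps|V(H)|$ vertices.

\begin{theorem}\label{thm-forest}
For every $\eps>0$ and all positive integers $d$ and $r$, there exists a bipartite graph of average degree at least $d$
all of whose minors at depth $r$ are $\eps$-acyclic.
\end{theorem}

For $\eps<1$, an $\eps$-acyclic graph $H$ satisfies $\alpha(H)\ge(1-\eps)|V(H)|/2$, and subgraphs of minors at depth $r$ are again minors at depth $r$.
So all these minors have Hall ratio at most $2/(1-\eps)$. Take one graph for each $r\ge1$, with $d=r$ and $\eps=1/(r+1)$.
For any given depth, all but finitely many of the chosen graphs have only minors of Hall ratio at most $4$ at this depth.
Hence, we obtain the following.

\begin{corollary}\label{cor-negative}
There exists a class of graphs of unbounded average degree whose minors at depth $r$ have bounded Hall ratio for every $r$.
\end{corollary}

How dense can such graphs be? This turns out to be a question about regular subgraphs.
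In 1975, Erd\H{o}s and Sauer~\cite{erdos} asked for the maximum number of edges of an $n$-vertex graph without a $k$-regular subgraph,
for fixed $k\ge 3$. Pyber, R\"odl and Szemer\'edi~\cite{prs} gave a construction with $\Omega(n\log\log n)$ edges, and
Janzer and Sudakov~\cite{js} proved the matching upper bound; see~\cite{cjmm} for the dependence on $k$.
We extend this to subdivisions. A subdivision has \emph{stretch at most $\ell$} if each edge is replaced by a path of length at most $\ell$.
In the \emph{$1$-subdivision}, all the paths have length two.

Write $f^{(t)}$ for the $t$-fold iterate of a function $f$, and for positive integers $x$ put
$$T_0(x)=2^{2^x},\qquad T_{j+1}(x)=T_j^{(x)}(x).$$
Let
$$\lambda_j(n)=\min\{x\ge 1:T_j(x)\ge n\},\qquad \lambda(n)=\min\{j\ge 0:T_j(2)\ge n\}.$$
Then $\lambda_0(n)=\Theta(\log\log n)$, $\lambda_1(n)=\Theta(\log^*n)$, $\lambda_2(n)=\Theta(\log^{**}n)$, and so on.
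All these functions tend to infinity, and $\lambda_{j+1}=o(\lambda_j)$.
The function $\lambda$ is the \emph{inverse Ackermann function}, whose usual definitions agree up to an additive constant.
It satisfies $\lambda=o(\lambda_j)$ for every $j$.

\begin{theorem}\label{thm-es}
Fix integers $k\ge 4$ and $\ell\ge 1$, and let $j=\lfloor\log_2\ell\rfloor$. The maximum number of edges of an $n$-vertex graph
that contains no subdivision of stretch at most $\ell$ of a $k$-regular graph is $\Theta(n\lambda_j(n))$.
\end{theorem}

Thus, allowing each edge to be subdivided once lowers the Erd\H{o}s--Sauer threshold from $n\log\log n$ to $n\log^*n$,
and each further doubling of the stretch lowers it by exactly one level. The case $\ell=1$ is the result of~\cite{prs,js},
and the upper bound of~\cite{js} is the base of our induction. The Hall ratio obeys the same law.

\begin{theorem}\label{thm-hall}
Fix an integer $r\ge 1$ and a real number $c\ge 3r+5$, and let $j=\lfloor\log_2 r\rfloor$. The maximum number of edges of an $n$-vertex graph
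all of whose minors at depth $r$ have Hall ratio at most $c$ is $\Theta(n\lambda_j(n))$.
\end{theorem}

Our estimates are uniform in $j$, so we can also fix the average degree and ask for the depth.

\begin{theorem}\label{thm-depth}
For every real number $c>2$ and integer $k\ge 3$, there exists $d_0$ such that for each fixed integer $d\ge d_0$,
both of the following quantities are $\Theta(2^{\lambda(n)})$:
\begin{itemize}
\item the least $r$ such that every $n$-vertex graph of average degree at least $d$ has a minor at depth $r$ of Hall ratio greater than $c$;
\item the least $\ell$ such that every $n$-vertex graph of average degree at least $d$ contains a subdivision of stretch at most $\ell$ of a $k$-regular graph.
\end{itemize}
\end{theorem}

For comparison, graphs of logarithmic girth show that stretch $\Omega(\log n)$ can be necessary if the $k$-regular graph is prescribed in advance.

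Our examples are subgraphs of the layered random graphs of Pyber, R\"odl and Szemer\'edi. These graphs were also used in~\cite{dow},
and variants of them appear in~\cite{cjmm,jss,nw,steiner}. From~\cite{prs,dow,steiner} we take the observation that
only one layer matters to a subgraph of a given size. The new ingredient is a recursive way of discarding edges, which moves the vertices of each layer
far apart while keeping the average degree large. Recursions of Ackermann type were used to obtain large girth by Alon et al.~\cite{akrwz},
and Dragani\'c~\cite{drag} obtained poorly expanding graphs of average degree $\Omega(\log^*n)$ by repeatedly adding matchings between distant vertices.
For the upper bounds, we split the vertices by degree as in~\cite{js}, with thresholds that are iterates of the previous level of the hierarchy.
Such thresholds are familiar from the study of superconcentrators~\cite{ddpw}.

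The upper bound of Theorem~\ref{thm-es} holds for $k=3$ as well, but in this case we only prove the lower bound with $j$ increased by an absolute constant.
Similarly, we do not know the exact level in Theorem~\ref{thm-hall} when $c$ is small.

\begin{problem}
Determine the order of magnitude in Theorem~\ref{thm-es} for $k=3$ and every $\ell$, and in Theorem~\ref{thm-hall} for $2<c<3r+5$.
\end{problem}

Section~\ref{sec-be} derives the consequences for sparse graph classes. The upper bounds are proved in Section~\ref{sec-upper}.
Section~\ref{sec-lower} contains the construction and completes the proofs of Theorems~\ref{thm-forest}, \ref{thm-es}, \ref{thm-hall} and~\ref{thm-depth}.

\section{Classes with Bounded Expansion}\label{sec-be}

All graphs are finite and simple, and logarithms are binary. We describe a minor $H$ of $G$ at depth $r$ by a \emph{model}.
This consists of pairwise disjoint rooted trees $R_v\subseteq G$ of depth at most $r$, one for each $v\in V(H)$,
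and of an edge of $G$ between $R_u$ and $R_v$ for each $uv\in E(H)$. Let $P_{uv}$ be the path that runs from the root of $R_u$
through this edge to the root of $R_v$ within these two trees. It has length at most $2r+1$.
Note that $H$ is also a minor at depth $r$ of the union of the roots and the paths $P_e$.
If $G$ contains a subdivision of $H$ of stretch at most $2r+1$, then $H$ is a minor of $G$ at depth $r$.

Let us call a class \emph{Hall-sparse} if, for each $r$, the minors at depth $r$ of its members have bounded Hall ratio.
It is shown in~\cite{dow} that some nowhere dense classes are not Hall-sparse. Together with Corollary~\ref{cor-negative}, this gives
$$\text{bounded expansion}\ \subsetneq\ \text{Hall-sparse}\ \subsetneq\ \text{nowhere dense}.$$
The first inclusion is strict by a very small margin, which we can describe exactly.

\begin{corollary}\label{cor-growth}
For a function $g:\mathbb{N}\to\mathbb{R}^+$, the following are equivalent.
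\begin{enumerate}[(i)]
\item Some Hall-sparse class contains an $n$-vertex graph of average degree at least $g(n)$ for every sufficiently large $n$.
\item We have $g=O(\lambda_j)$ for every $j$.
\end{enumerate}
In particular, a Hall-sparse class can have average degree at least $\lambda(n)$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm-hall} with $r=2^j$ shows that (i) implies (ii). If (ii) holds, then $g=o(\lambda_j)$ for every $j$.
By the quantitative form of Theorem~\ref{thm-forest} (Proposition~\ref{prop-forest} below), there are integers $n_1<n_2<\cdots$ such that
for $n_r\le n<n_{r+1}$, some $n$-vertex graph of average degree at least $g(n)$ has only $\tfrac12$-acyclic minors at depth $r$.
Choose one such graph for each $n\ge n_1$. At any given depth, all but finitely many of them have only minors of Hall ratio at most $4$.
So they form a Hall-sparse class.
\end{proof}

Theorem~\ref{thm-forest} also extends the separation between $\rho$ and $\chi_f$ from subgraphs to shallow minors.

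\begin{corollary}
For every $\eps>0$ and all positive integers $c$ and $r$, there exists a graph of fractional chromatic number at least $c$
all of whose minors at depth $r$ are $\eps$-acyclic.
\end{corollary}
\begin{proof}
We may assume $c\ge 10$. Apply Theorem~\ref{thm-forest} with depth $3r+1$ and $d=256c^3$ to obtain a graph $G$.
By~\cite[Theorem~1]{dow}, every graph of average degree at least $256c^3$, and so $G$, contains the $1$-subdivision of a graph $H$ with $\chi_f(H)\ge c$.
Each minor of $H$ at depth $r$ is a minor of $G$ at depth $3r+1$.
\end{proof}

Hall-sparse classes have natural descriptions that do not mention independent sets. To obtain them, we use two known results.
The first one is also needed in Section~\ref{sec-upper}.

\begin{theorem}[Janzer and Sudakov~\cite{js}]\label{thm-js}
For every positive integer $k$ there exists $C_0$ such that for all $\Delta\ge 4$, every graph of maximum degree at most $\Delta$
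and average degree at least $C_0\log\log\Delta$ has a $k$-regular subgraph.
\end{theorem}

\begin{theorem}[Dvo\v{r}\'ak~\cite{thesis}; see also {\cite[Chapter~4]{sparsity}}]\label{thm-top}
For every $r$ there exists $b$ such that every graph with a minor at depth $r$ of average degree $D\ge b$
contains a subdivision of stretch at most $2r+1$ of a graph of average degree at least $D^{1/b}$.
\end{theorem}

\begin{proposition}
For a class $\CC$, the following are equivalent.
\begin{enumerate}[(i)]
\item The class $\CC$ is Hall-sparse.
\item For every $\ell$ there exists $k$ such that no graph in $\CC$ contains a subdivision of stretch at most $\ell$ of a $k$-regular graph.
\item For every $r$ and $\eps>0$ there exists $\Delta$ such that every minor $H$ at depth $r$ of a graph in $\CC$
has a set $S$ of at most $\eps|V(H)|$ vertices for which $H-S$ has maximum degree at most $\Delta$.
\end{enumerate}
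\end{proposition}
\begin{proof}
Assume (i), and let an integer $c$ bound the Hall ratio of the minors at depth $\ell$.
If $k$ is large, then Theorem~\ref{thm-js}, applied to a maximum cut, shows that every $k$-regular graph has a bipartite $256c^4$-regular subgraph.
By Lemma~\ref{lemma-reg} below, this subgraph contains the $1$-subdivision of a graph $H$ with $\rho(H)>c$.
If (ii) failed for this $k$, then a graph in $\CC$ would contain a subdivision of $H$ of stretch at most $2\ell$, contrary to the choice of $c$.

Assume (ii), let $k$ correspond to $\ell=2r+1$, and let $\Delta$ be a large integer.
Given $H$, let $H'$ be a maximal spanning subgraph of $H$ of maximum degree at most $\Delta$, and let $S$ be the set of vertices of degree $\Delta$ in $H'$.
All edges of $H-S$ belong to $H'$, so it suffices to bound $|S|$. Suppose that $|S|>\eps|V(H)|$. Then $H'$ has average degree at least $\eps\Delta$.
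The union of the roots and the paths $P_e$ for $e\in E(H')$ has maximum degree at most $2\Delta$, and it has $H'$ as a minor at depth $r$.
By Theorem~\ref{thm-top}, it contains a subdivision of stretch at most $\ell$ of a graph of average degree at least $(\eps\Delta)^{1/b}$
and maximum degree at most $2\Delta$. For large $\Delta$, this graph has a $k$-regular subgraph by Theorem~\ref{thm-js}, a contradiction. So (iii) holds.

Finally, (iii) with $\eps=1/2$ bounds the Hall ratio by $2(\Delta+1)$.
\end{proof}

\section{Regular subdivisions}\label{sec-upper}

We use the following monotonicity properties without comment: $T_j(x)>x$, and $T_j(x)$ is non-decreasing in both $j$ and $x$.

The upper bounds rest on a trade-off. If many vertices have degrees in the same range, then by passing to a $1$-subdivision
we can raise the average degree to a power of the bottom of this range, while the maximum degree stays below its top.
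The first step is a standard counting argument, of the kind used in~\cite{subdivchar}.
The vertices of a subdivision of $H$ that correspond to $V(H)$ are its \emph{branch vertices}.

\begin{lemma}\label{lemma-pairs}
Let $D>k\ge 2$ be integers. Let $G$ be a bipartite graph with the bipartition $(A,B)$ that does not contain $K_{k,k}$.
If $|A|\ge D^k|B|>0$ and all vertices of $A$ have degree at least $k$, then $G$ contains the $1$-subdivision
of a graph of minimum degree at least $D$ with all branch vertices in $B$.
\end{lemma}
\begin{proof}
Let $H$ be a graph on $B$ with as many edges as possible, subject to the condition that its edges can be assigned distinct vertices of $A$,
each adjacent to both ends of its edge. Fix such an assignment. Suppose that $H$ has no subgraph of minimum degree at least $D$.
Then $B$ can be ordered so that each vertex has fewer than $D$ earlier neighbors in $H$. Hence, $H$ has at most $D|B|$ edges
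and at most $D^{k-1}|B|$ cliques of size $k$.

By maximality, the neighborhood of each unassigned vertex of $A$ is a clique in $H$, and so it contains a clique of size $k$.
Any $k$ vertices of $B$ have at most $k-1$ common neighbors. Therefore,
$$|A|\le D|B|+(k-1)D^{k-1}|B|\le kD^{k-1}|B|<D^k|B|,$$
a contradiction.
\end{proof}

\begin{theorem}\label{thm-force}
For every integer $k\ge 2$ there exists $C$ such that the following holds for all integers $j\ge 0$ and $x\ge 1$.
Every graph of average degree at least $Cx$ and maximum degree at most $(CT_j(x))^{k+1}$
contains a subdivision of stretch at most $2^j$ of a bipartite $k$-regular graph.
\end{theorem}
\begin{proof}
We have $\log\log\bigl((CT_0(x))^{k+1}\bigr)\le x+\log(k+1)+\log(1+\log C)$.
So by Theorem~\ref{thm-js}, we can choose a multiple $C\ge 16k$ of $4$ such that
\begin{quote}
$(\ast)$ for every $x\ge 1$, every graph of average degree at least $Cx/8$ and maximum degree at most $(CT_0(x))^{k+1}$ has a $k$-regular subgraph.
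\end{quote}
We proceed by induction on $j$, for all $x$ simultaneously. For $j=0$, apply $(\ast)$ to a spanning bipartite subgraph with at least half of the edges.

Suppose that the statement holds for $j$, and consider a graph of average degree at least $Cx$ and maximum degree at most $(CT_{j+1}(x))^{k+1}$.
It has a bipartite subgraph of average degree at least $Cx/2$, and hence one of minimum degree at least $d=Cx/4$.
Let $(A,B)$ be the bipartition of the latter, with $|A|\ge|B|$. Keep exactly $d$ edges at each vertex of $A$, and call the resulting graph $G$.
We may assume that $G$ does not contain $K_{k,k}$.

For $0\le t\le x$, let $y_t=T_j^{(t)}(x)$ and $\Delta_t=(Cy_t)^{k+1}$. Since $y_x=T_{j+1}(x)$, all degrees are at most $\Delta_x$.
Let $B_0$ be the set of vertices of $B$ of degree at most $\Delta_0$ in $G$, and for $1\le t\le x$, let $B_t$ be the set of those
with degree in $(\Delta_{t-1},\Delta_t]$. Let $e_t$ be the number of edges of $G$ incident with $B_t$, so that $e_0+\cdots+e_x=d|A|$.

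If $e_0\ge d|A|/2$, then $G[A\cup B_0]$ has average degree at least $d/2=Cx/8$ and maximum degree at most $\Delta_0\le (CT_0(x))^{k+1}$,
and we are done by $(\ast)$. Otherwise, there exists $t\ge 1$ with
$$e_t\ge \frac{d|A|}{2x}=\frac{C|A|}{8}\ge 2k|A|.$$
Let $A'$ be the set of vertices of $A$ with at least $k$ neighbors in $B_t$. At least $e_t/2$ edges join $A'$ to $B_t$.
Put $D=Cy_{t-1}$. Since $D\ge 2d$, we get
$$|A'|\ge\frac{e_t}{2d}\ge\frac{D^{k+1}|B_t|}{2d}\ge D^k|B_t|>0.$$
By Lemma~\ref{lemma-pairs}, $G[A'\cup B_t]$ contains the $1$-subdivision of a graph $H$ of minimum degree at least $Cy_{t-1}$ with branch vertices in $B_t$.
The maximum degree of $H$ is at most $\Delta_t=(CT_j(y_{t-1}))^{k+1}$. By the induction hypothesis with $y_{t-1}$ in place of $x$,
the graph $H$ contains a subdivision of stretch at most $2^j$ of a bipartite $k$-regular graph.
In $G$, this becomes a subdivision of stretch at most $2^{j+1}$.
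\end{proof}

One more doubling of the stretch takes us from regular graphs to graphs of large Hall ratio.
The proof adapts the random pairing argument of~\cite[Section~3]{dow}.

\begin{lemma}\label{lemma-reg}
Let $c$ be a positive integer and let $k=256c^4$. Every bipartite $k$-regular graph contains the $1$-subdivision of a graph of Hall ratio greater than $c$.
\end{lemma}
\begin{proof}
Let $(A,B')$ be the bipartition, with $|A|=|B'|=s\ge k$. Let $m=\lceil s/\sqrt{k}\rceil$ and $p=m/s$.
Then $p\le 2/\sqrt{k}=1/(8c^2)$ and $kp\ge\sqrt{k}\ge 2c$.
For $B\subseteq B'$ and $v\in A$, let $b(v)$ be the number of neighbors of $v$ in $B$. If $B$ is a uniformly random set of size $m$,
then the expectation of $b(v)^2$ is at most $k^2p^2+kp\le 2k^2p^2$. So we can fix a set $B$ of size $m$ with $\sum_{v\in A}b(v)^2\le 2k^2p^2s$.

Let $A'=\{v\in A:b(v)\ge 2\}$. Each vertex of $A'$ independently picks a uniformly random pair of its neighbors in $B$.
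Let $H$ be the graph on $B$ whose edges are the picked pairs. The given graph contains the $1$-subdivision of $H$.

Consider $I\subseteq B$ with $|I|\ge m/c$, and let $z(v)=\max(0,|N(v)\cap I|-1)$. Then
$$\sum_{v\in A'}z(v)=\sum_{v\in A}z(v)\ge k|I|-s\ge\frac{kps}{c}-s\ge\frac{kps}{2c}.$$
The pair picked by $v$ lies in $I$ with probability at least $z(v)^2/b(v)^2$. By the Cauchy--Schwarz inequality,
$$\sum_{v\in A'}\frac{z(v)^2}{b(v)^2}\ge\frac{(kps/2c)^2}{2k^2p^2s}=\frac{s}{8c^2}\ge m.$$
Hence, $I$ is independent in $H$ with probability at most $e^{-m}$. There are at most $2^m$ choices of $I$, so $\alpha(H)<m/c$ with positive probability.
\end{proof}

Combining Theorem~\ref{thm-force} for $k=256\lceil c\rceil^4$ with Lemma~\ref{lemma-reg}, we find a subdivision of stretch at most $2^{j+1}$
of a graph of Hall ratio greater than $c$. This yields the following.

\begin{corollary}\label{cor-force}
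For every $c>0$ there exists $C$ such that for all integers $j\ge 0$ and $x\ge 1$, every graph with at most $T_j(x)$ vertices and average degree at least $Cx$
has a minor at depth $2^j$ of Hall ratio greater than $c$.
\end{corollary}

\section{Almost acyclic minors}\label{sec-lower}

We start with an outline. The graph of Pyber, R\"odl and Szemer\'edi consists of a set $A$ and of layers $B_1,\ldots,B_M$ of rapidly decreasing sizes,
and each vertex of $A$ has one random neighbor in each layer. For a minor with $s$ vertices, one layer $B_i$ is critical.
The later layers are too small to matter, and the earlier ones are so large that the minor meets them in an almost acyclic way.
A dense regular graph can thus only arise from short paths between vertices of $B_i$ through the earlier layers.
We destroy all these paths by discarding edges. Each vertex of $A$ keeps only $d$ of its $M$ neighbors, and $M$ has to be enormous compared to $d$.

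A set of vertices is \emph{$\sigma$-scattered} in a graph if any two of its elements are at distance at least $\sigma$.
Throughout this section, $j\ge 0$ and $d\ge 1$ are integers, $0<\eps\le 1$, and
$$L=2^{j+1},\qquad K=\lceil 100L/\eps\rceil,\qquad D_i=2^{K^i}\quad(i\ge 0).$$
Note that $K\ge 200$, $D_0=2$ and $D_{i+1}=D_i^K$. All our lower bounds come from the following theorem.

\begin{theorem}\label{thm-main}
There exists a bipartite graph $G=G(j,\eps,d)$ with at most $T_j(2^Kd)$ vertices, average degree at least $d$ and girth at least $2L$,
which has the following property. For every positive integer $s$, there are disjoint sets $Y,Z\subseteq V(G)$ such that
\begin{enumerate}[(a)]
\item $|Y|\le\eps s$,
\item $Z$ is $2L$-scattered in $G-Y$, and
\item every minor $H$ of $G-(Y\cup Z)$ at depth $L$ with at most $s$ vertices has at most $(1+\eps)|V(H)|$ edges.
\end{enumerate}
\end{theorem}

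We first fix the number of layers. Let $m_i=D_i^{2L}$, and define functions on non-negative integers by
$$f_0(i)=i+1,\qquad f_{h+1}(i)=f_h^{(m_i)}(i).$$
Clearly $f_h(i)>i$. Let $M=f_j^{(d)}(0)$ and $N=D_M$.

\begin{lemma}\label{lemma-size}
We have $2N\le D_{M+1}\le T_j(2^Kd)$.
\end{lemma}
\begin{proof}
The first inequality is clear. If $j=0$, then $M=d$, and the second one follows from $K^{d+1}\le 2^{K(d+1)}\le 2^{2^Kd}$.

Let $j\ge 1$ and write $\phi(i)=D_{i+1}$. We claim that $\phi(f_h(i))\le T_{h-1}(\phi(i))$ for all $h\ge 1$ and $i\ge 0$.
We have $f_1(i)+1=i+1+m_i\le 2m_i$, and
$$2m_i\log K\le 2^{K/2}m_i\le D_i^{K-2L}m_i=\phi(i).$$
So $\log\log\phi(f_1(i))=(f_1(i)+1)\log K\le\phi(i)$, which is the claim for $h=1$.
If the claim holds for $h$, then since $m_i\le\phi(i)$,
$$\phi(f_{h+1}(i))\le T_{h-1}^{(m_i)}(\phi(i))\le T_h(\phi(i)).$$
This proves the claim. Consequently, $\phi(M)\le T_{j-1}^{(d)}(2^K)\le T_j(2^Kd)$.
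\end{proof}

Let $A,B_1,\ldots,B_M$ be disjoint sets with $|A|=N$ and $|B_i|=N/D_i$. For $1\le i\le M$,
\begin{equation}\label{eq-tail}
|B_i\cup\cdots\cup B_M|\le 2N/D_i\le N.
\end{equation}
The next lemma provides a version of the graph of~\cite{prs} in which the degrees in each layer are prescribed.

\begin{lemma}\label{lemma-host}
There exists a bipartite graph $\Gamma$ with the bipartition $(A,B_1\cup\cdots\cup B_M)$ such that the following holds for $1\le i\le M$.
Each vertex of $A$ has exactly one neighbor in $B_i$, each vertex of $B_i$ has degree $D_i$, and
every subgraph $F$ of $\Gamma[A\cup B_1\cup\cdots\cup B_{i-1}]$ with at most $N/\sqrt{D_i}$ vertices has at most $(1+14/K)|V(F)|$ edges.
\end{lemma}
\begin{proof}
Independently for each $h\in\{1,\ldots,M\}$, choose a uniformly random bijection from $A$ to $B_h\times\{1,\ldots,D_h\}$, and
join each vertex of $A$ to the first coordinate of its image. The degrees are then as required.
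A prescribed set of $u$ edges between $A$ and $B_h$ cannot be present if two of them share a vertex of $A$.
Otherwise, it is present with probability at most
$$\frac{D_h^u}{N(N-1)\cdots(N-u+1)}\le\frac{D_h^u}{(N!)^{u/N}}\le\Bigl(\frac{eD_h}{N}\Bigr)^u.$$

The last condition is trivial for $i=1$. Let $i\ge 2$ and $D=D_{i-1}$, and consider an integer $s$ with $1\le s\le N/\sqrt{D_i}=ND^{-K/2}$.
Put $t=\lfloor(1+14/K)s\rfloor+1$, so that $t\le 3s$ and $t-s>14s/K$.
The probability that $\Gamma[A\cup B_1\cup\cdots\cup B_{i-1}]$ has a subgraph with $s$ vertices and $t$ edges is at most
\begin{align*}
\binom{2N}{s}\binom{\binom{s}{2}}{t}\Bigl(\frac{eD}{N}\Bigr)^t
&\le\Bigl(\frac{2eN}{s}\Bigr)^s\Bigl(\frac{es}{2}\Bigr)^t\Bigl(\frac{eD}{N}\Bigr)^t\\
&\le(e^3D)^t\Bigl(\frac{s}{N}\Bigr)^{t-s}\le D^{6s}D^{-7s}=D^{-s},
\end{align*}
where we used $D\ge D_1>e^3$. The sum of these bounds over all $i$ and $s$ is at most $4/D_1<1$.
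\end{proof}

We now choose a spanning subgraph of $\Gamma$ in $M$ \emph{steps}. Let $G_0$ be the edgeless graph on $A$.
In step $i$, we select a set $A_i\subseteq A$, possibly empty, which is required to be $(2L-2)$-scattered in $G_{i-1}$.
We obtain $G_i$ from $G_{i-1}$ by adding the vertices of $B_i$ and all edges of $\Gamma$ between $A_i$ and $B_i$.
Note that $G_i$ is an induced subgraph of all later graphs, and that its maximum degree is at most $\max(i,D_i)=D_i$.

Our task is to select each vertex of $A$ exactly $d$ times. The difficulty is that each step shortens distances and raises the degrees,
so a set that was scattered need not remain so. The key lemma shows that we can nevertheless make progress, by doubling the guaranteed distance.
For $0\le h\le j$, let
$$\sigma_h=2^{j+2-h}-2.$$
Thus $\sigma_0=2L-2$, $\sigma_j=2$, and $\sigma_{h-1}=2\sigma_h+2$ for $h\ge 1$.

\begin{lemma}\label{lemma-thin}
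Let $0\le h\le j$. Suppose that $i$ steps have been performed, that $f_h(i)\le M$, and that $S\subseteq A$ is $\sigma_h$-scattered in $G_i$.
Then steps $i+1,\ldots,f_h(i)$ can be performed so that the sets selected in them are pairwise disjoint and have union $S$.
\end{lemma}
\begin{proof}
We use induction on $h$. If $h=0$, then we select $A_{i+1}=S$. Let $h\ge 1$.
In $G_i$, each vertex has at most $D_i+D_i^2+\cdots+D_i^{2L-3}<m_i$ other vertices at distance at most $2L-3$.
So we can greedily partition $S$ into sets $S_1,\ldots,S_{m_i}$, possibly empty, each of them $(2L-2)$-scattered in $G_i$.

We process these sets in order. Suppose that $i'=f_{h-1}^{(t-1)}(i)$ steps have been performed, and that the sets
$A_{i+1},\ldots,A_{i'}$ partition $S_1\cup\cdots\cup S_{t-1}$. We claim that $S_t$ is $\sigma_{h-1}$-scattered in $G_{i'}$.

Consider a path $P$ in $G_{i'}$ between distinct vertices $u,v\in S_t$. If $P\subseteq G_i$, then its length is at least $2L-2\ge\sigma_{h-1}$.
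Otherwise, $P$ meets $B_{i+1}\cup\cdots\cup B_{i'}$. Let $u'$ be the vertex just before the first visit of $P$ to this set,
and let $v'$ be the vertex just after the last visit. Then $u',v'\in S_1\cup\cdots\cup S_{t-1}$.
Hence, the subpaths from $u$ to $u'$ and from $v'$ to $v$ lie in $G_i$, and each of them joins two distinct vertices of $S$.
Both have length at least $\sigma_h$, and there are at least two edges of $P$ between them. So $P$ has length at least $2\sigma_h+2=\sigma_{h-1}$, as claimed.

By the induction hypothesis, we can perform steps $i'+1,\ldots,f_{h-1}(i')$ so that the selected sets partition $S_t$.
When all $m_i$ sets have been processed, the number of performed steps is $f_{h-1}^{(m_i)}(i)=f_h(i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The set $A$ is independent, and so it is $\sigma_j$-scattered at all times. Apply Lemma~\ref{lemma-thin} with $h=j$ and $S=A$ consecutively $d$ times.
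This takes exactly $M$ steps. Let $G=G_M$. Every vertex of $A$ has degree $d$ in $G$. By~\eqref{eq-tail} and Lemma~\ref{lemma-size}, $G$ has at most
$2N\le T_j(2^Kd)$ vertices, and its average degree is at least $d$.

Consider a path in $G_i$ between distinct vertices of $B_i$ with no internal vertex in $B_i$, or a cycle in $G_i$ with exactly one vertex in $B_i$.
Deleting its vertices in $B_i$ leaves a path in $G_{i-1}$ with both ends in $A_i$. These ends are distinct, since a vertex of $A$ has at most one neighbor in $B_i$.
So the original path or cycle has length at least $(2L-2)+2=2L$. It follows that $B_i$ is $2L$-scattered in $G_i$.
By considering the last layer that a cycle meets, we also see that $G$ has girth at least $2L$.

Given $s$, let $i\in\{0,\ldots,M\}$ be the smallest index such that the set $Y=B_{i+1}\cup\cdots\cup B_M$ has at most $\eps s$ elements.
If $i=0$, then $G-Y$ is edgeless and we take $Z=\emptyset$. Otherwise, let $Z=B_i$. Since $G-Y=G_i$, both (a) and (b) hold.
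The minimality of $i$ and~\eqref{eq-tail} give $\eps s<2N/D_i$.

Suppose that (c) fails. After deleting edges, we obtain a minor $H$ of $G_{i-1}$ at depth $L$ with $h\le s$ vertices and
$t=\lfloor(1+\eps)h\rfloor+1\le 3h$ edges. Let $F$ be the union of the roots and the paths $P_e$ of a model of $H$. Then
$|V(F)|\le h+2Lt\le 7Lh$, and so
$$|V(F)|\le 7Ls<\frac{14LN}{\eps D_i}\le\frac{KN}{D_i}\le\frac{N}{\sqrt{D_i}},$$
because $\sqrt{D_i}\ge 2^{K/2}\ge K$. The graph $F$ consists of $h$ disjoint trees and $t$ further edges. Therefore,
$$|E(F)|-|V(F)|=t-h>\eps h\ge\frac{\eps}{7L}|V(F)|\ge\frac{14}{K}|V(F)|.$$
This contradicts Lemma~\ref{lemma-host}.
\end{proof}

We next draw three conclusions about $G=G(j,\eps,d)$. In each of the proofs we consider a graph $H$, and $Y$ and $Z$ denote the sets
given by Theorem~\ref{thm-main} for $s=|V(H)|$.

\begin{lemma}\label{lemma-acyclic}
If $1\le r\le\eps L/8$, then every minor of $G$ at depth $r$ is $4\eps$-acyclic.
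\end{lemma}
\begin{proof}
Let $q=\lceil 1/\eps\rceil$. We have $(2q+1)(2r+1)\le 15r/\eps\le 2L$.
Fix a model of a minor $H$ at depth $r$. A cycle of length $t$ in $H$ yields a cycle of length at most $t(2r+1)$ in $G$. So $H$ has girth at least $2q+1$.

Delete the vertices of $H$ whose trees meet $Y$; there are at most $\eps s$ of them.
Let $H_1$ be the union of those components of the remaining graph that contain a cycle, and let $W$ be the set of vertices of $H_1$ whose trees meet $Z$.
A path of length $t$ in $H_1$ between distinct vertices of $W$ yields a path of length less than $(t+1)(2r+1)$ in $G-Y$ between distinct vertices of $Z$.
By (b), $t\ge 2q+1$. Thus the balls of radius $q$ in $H_1$ around the vertices of $W$ are disjoint.
Each of them has more than $q$ vertices, since all components of $H_1$ do. Hence, $|W|\le s/q\le\eps s$.

The graph $H_1-W$ is a minor of $G-(Y\cup Z)$ at depth $r$. Consider a component of $H_1-W$ that contains a cycle and has $h$ vertices.
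Then $h\ge q$, and by (c), at most $\eps h+1\le 2\eps h$ edges of the component lie outside a fixed spanning tree.
Deleting $W$ and one end of each such edge turns $H_1$ into a forest. In total, we have deleted at most $4\eps s$ vertices of $H$.
\end{proof}

The other two conclusions hold up to $L-1$, which is what makes our bounds tight.

\begin{lemma}\label{lemma-noreg}
If $k\ge 4$ and $\eps\le\frac{1}{6(k+1)}$, then $G$ contains no subdivision of stretch at most $L-1$ of a $k$-regular graph.
\end{lemma}
\begin{proof}
Suppose that $G$ contains such a subdivision of a $k$-regular graph $H$. Split $E(H)$ into three sets.
The set $E_1$ consists of the edges whose paths meet $Y$, the set $E_2$ of those whose paths avoid $Y$ and meet $Z$, and $E_3$ of the remaining ones.
Here each path includes its ends. A vertex of $G$ lies on at most $k$ of the paths, so $|E_1|\le k\eps s$.
The graph formed by $E_3$ is a minor of $G-(Y\cup Z)$ at depth $L$, so $|E_3|\le(1+\eps)s$.

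For $z\in Z$, the edges of $E_2$ whose paths contain $z$, if there are any, form a star with at most $k$ edges.
The branch vertices of this star are at distance at most $L-1$ from $z$ in $G-Y$. By (b), the stars for distinct vertices of $Z$ are vertex-disjoint.
Hence, $|E_2|\le\frac{k}{k+1}s$. Since $|E(H)|=ks/2$, we conclude that
$$\frac{k}{2}-1-\frac{k}{k+1}\le(k+1)\eps\le\frac16.$$
But for $k\ge 4$, the left-hand side is at least $1/5$.
\end{proof}

\begin{lemma}\label{lemma-smallhall}
If $1\le r\le L-1$ and $\eps\le\frac{1}{3r+5}$, then every minor of $G$ at depth $r$ has Hall ratio at most $3r+5$.
\end{lemma}
\begin{proof}
It suffices to show that $\alpha(H)\ge s/(3r+5)$ for every minor $H$ at depth $r$. Fix a model of $H$, and let $U$ be the set of vertices whose trees avoid $Y$.
Then $|U|\ge(1-\eps)s$. By (b), the tree of a vertex $u\in U$ contains at most one vertex of $Z$, which we denote by $z_u$ if it exists.
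For $0\le p\le r$, let $U_p$ be the set of vertices $u\in U$ such that $z_u$ has depth $p$ in $R_u$. Let $U_\infty$ be the set of the remaining vertices of $U$.

Let $uv$ be an edge of $H[U_p]$ with $p\le r$, and suppose that $P_{uv}$ contains $z_u$.
Walk from $z_u$ along $P_{uv}$ to the root of $R_v$, and then down to $z_v$. This walk avoids $Y$ and has length at most
$$(r-p)+1+r+p=2r+1<2L,$$
which contradicts (b). By symmetry, $P_{uv}$ avoids $Z$.

It follows that $U_0$ is independent, and that for $p\in\{1,\ldots,r,\infty\}$, the graph $H[U_p]$ is a minor of $G-(Y\cup Z)$ at depth $r$.
By (c), all its subgraphs have average degree at most $2(1+\eps)<3$, so it is $3$-colorable.
Therefore, $\chi(H[U])\le 3r+4$ and $\alpha(H)\ge(1-\eps)s/(3r+4)\ge s/(3r+5)$.
\end{proof}

It remains to adjust the number of vertices. For $n\ge|V(G)|$, the \emph{$n$-vertex extension} of $G$ consists of
$\lfloor n/|V(G)|\rfloor$ disjoint copies of $G$ and of the necessary number of isolated vertices. Its average degree is at least $d/2$.
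It satisfies the conclusions of Lemmas~\ref{lemma-acyclic}, \ref{lemma-noreg} and~\ref{lemma-smallhall} whenever $G$ does, since
they are preserved by disjoint unions.

For fixed $j$ and $\eps$ and for large $n$, let $d=\lfloor(\lambda_j(n)-1)/2^K\rfloor$. Then $d\ge 1$ and $T_j(2^Kd)<n$.
Let $G_n(j,\eps)$ denote the $n$-vertex extension of $G(j,\eps,d)$. It is bipartite and has $\Omega(n\lambda_j(n))$ edges.
We can now prove the main results, starting with a statement that implies Theorem~\ref{thm-forest}.

\begin{proposition}\label{prop-forest}
Let $0<\eps\le 1$, and let $r\ge 1$ and $j$ be integers with $2^j\ge 16r/\eps$. For all sufficiently large $n$, there exists a bipartite graph with $n$ vertices
and $\Omega(n\lambda_j(n))$ edges all of whose minors at depth $r$ are $\eps$-acyclic.
\end{proposition}
\begin{proof}
Take $G_n(j,\eps/4)$ and apply Lemma~\ref{lemma-acyclic}.
\end{proof}

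\begin{proof}[Proof of Theorems~\ref{thm-es} and~\ref{thm-hall}]
For $j$ as in the statements, we have $2^j\le\ell\le L-1$ and $2^j\le r\le L-1$, respectively.
The upper bounds follow from Theorem~\ref{thm-force} and Corollary~\ref{cor-force} with $x=\lambda_j(n)$.
The lower bounds are given by the graphs $G_n\bigl(j,\frac{1}{6(k+1)}\bigr)$ and $G_n\bigl(j,\frac{1}{3r+5}\bigr)$, by Lemmas~\ref{lemma-noreg} and~\ref{lemma-smallhall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-depth}]
Let $d_0=2C$, where $C$ is the larger of the constants from Theorem~\ref{thm-force} and Corollary~\ref{cor-force}.
These two results with $x=2$ and $j=\lambda(n)$ show that both quantities are at most $2^{\lambda(n)}$.

For the lower bounds, fix $\eps\le 1/16$ so that $2/(1-4\eps)\le c$. Let $n$ be large and let $j=\lambda(n)-2$.
We have $K=O(2^j)$, while $T_j(2)$ grows at least as fast as a tower of height $j$, because $T_{j+1}(2)\ge T_0(T_j(2))$.
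So $2^{K+1}d\le T_j(2)$, and
$$T_j(2^{K+1}d)\le T_j(T_j(2))=T_{j+1}(2)<n.$$
The $n$-vertex extension of $G(j,\eps,2d)$ has average degree at least $d$.
By Lemma~\ref{lemma-acyclic}, all its minors at depth $r=\lfloor\eps L/8\rfloor=\Omega(2^{\lambda(n)})$ are $4\eps$-acyclic.
Hence, they have Hall ratio at most $c$.

Moreover, none of these minors is $k$-regular. Indeed, deleting $t\le s/4$ vertices from a $k$-regular graph with $s$ vertices leaves
at least $k(s/2-t)\ge 3(s/2-t)\ge s-t$ edges, and thus a cycle. In particular, the extension contains no subdivision of stretch at most $r$ of a $k$-regular graph.
\end{proof}

\end{document}
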